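\documentclass{amsart}
\usepackage[a4paper,width=16cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qb}{q_{\mathrm{BT}}}

\title[Superlinear Dirichlet problems]{On superlinear Dirichlet problems\\ without the Ambrosetti-Rabinowitz condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the question of whether the Ambrosetti-Rabinowitz condition can be dropped from the existence theorem for superlinear and subcritical Dirichlet problems. In general it cannot. For every smooth bounded domain of $\R^n$, $n\ge2$, and every subcritical $q>\frac{n+1}{n-1}$, we construct an odd superlinear $f$, with $|f(x,s)|\le C|s|^q$, for which the Dirichlet problem for $-\Delta u=f(x,u)$ has only the trivial solution. The threshold is sharp. For $q>\frac{n}{n-2}$ the same happens for a Lane-Emden equation whose coefficient $a(x,|u|)$ lies between two positive constants.

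On the other hand, if $f$ is locally Lipschitz and does not depend on $x$, or depends on it in a controlled way, we prove that a positive solution always exists, with no convexity assumption on the domain.
\end{abstract}

\maketitle

\section{Introduction}

We study the existence of nontrivial solutions of
\begin{equation}\label{P}
-\Delta u=f(x,u)\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
where $\Omega\subset\R^n$, $n\ge2$, is a smooth bounded domain and $f\in C(\overline\Omega\times\R)$. The nonlinearity is \emph{subcritical},
\begin{equation}\label{sub}
|f(x,s)|\le C(1+|s|^q)\qquad\text{for some }q\in(1,2^*-1),
\end{equation}
and \emph{superlinear},
\begin{equation}\label{sup}
\lim_{s\to0}\frac{f(x,s)}s=0,\qquad\lim_{|s|\to\infty}\frac{f(x,s)}s=+\infty,\qquad\text{uniformly in }x.
\end{equation}
Here $2^*=2n/(n-2)$, with $2^*=\infty$ in the plane. We write $F(x,s):=\int_0^sf(x,t)\,dt$.

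The model is the Lane-Emden nonlinearity $|s|^{q-1}s$. In the paper that introduced the mountain pass theorem \cite{AR}, Ambrosetti and Rabinowitz proved that \eqref{P} has a nontrivial solution, and infinitely many when $f$ is odd, provided that in addition
\begin{equation}\label{AR}
0<\theta F(x,s)\le sf(x,s)\qquad\text{for some $\theta>2$ and all large $|s|$}.
\end{equation}
The mountain pass geometry already follows from \eqref{sub}--\eqref{sup}, and \eqref{AR} serves only to bound Palais-Smale sequences. A large literature has therefore tried to dispense with it. It has been replaced by nonquadraticity conditions \cite{CM}, and by monotonicity or quasi-monotonicity conditions on $f/s$ or $sf-2F$ \cite{Je,LW,MS}. With no substitute at all, Schechter and Zou \cite{SZ} proved that $-\Delta u=\lambda f(x,u)$ has a nontrivial solution in $H^1_0(\Omega)$ for \emph{almost every} $\lambda>0$, in the spirit of the monotonicity trick of Struwe and Jeanjean \cite{St,Je}. This says nothing about a given $\lambda$.

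A second approach is through a priori bounds for positive solutions. Brezis and Turner \cite{BT} obtained a positive solution under \eqref{sup} when $sf\ge0$ and $f=o(s^{(n+1)/(n-1)})$ as $s\to+\infty$. Gidas and Spruck \cite{GS} covered all subcritical $q$, assuming that $f/s^q$ converges uniformly to a positive continuous function. Souplet \cite{So} showed that a priori bounds may fail above the Brezis-Turner exponent; his examples, of the form $a(x)s^q$, do have mountain pass solutions. For $f=f(s)$, the existence theorems of de Figueiredo, Lions and Nussbaum \cite{dFLN,Li} require a convexity assumption on $\Omega$ or further structural conditions on $f$.

To our knowledge, the basic question has remained open: \emph{do \eqref{sub} and \eqref{sup} alone imply that \eqref{P} has a nontrivial solution?} We show that they do not, and we identify the exponent at which existence breaks down. We also show that the failure is due to the dependence of $f$ on $x$.

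\subsection{Background and main results}

By a solution we mean a weak solution in $H^1_0(\Omega)$. Under \eqref{sub}, solutions belong to $W^{2,p}(\Omega)$ for all $p<\infty$, hence to $C^1(\overline\Omega)$. We set
\[
\qb:=\frac{n+1}{n-1},\qquad\tilde2:=\frac n{n-2}\quad(\tilde 2:=\infty\text{ if }n=2),\qquad m:=\frac2{q-1}.
\]
Thus $mq=m+2$, and the conditions $q>\qb$ and $q>\tilde2$ read $m<n-1$ and $m<n-2$, respectively.

Our starting point is an idea of De Luca, Muratori and Soave \cite[Sections 4.3--4.4]{DMS}, who deal with the Lane-Emden equation on Riemannian models. Between the Serrin and Sobolev exponents of the model, they \emph{prescribe} a regular profile that turns into the singular one $r^{-m}$ at infinity, and they \emph{read the geometry off the equation}. They then observe that this global solution obstructs the shooting method for the Dirichlet problem, and deduce non-uniqueness in balls. We prescribe a whole ordered family of such profiles and read off the nonlinearity. The obstruction then occurs at every height and gives non-existence.

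The simplest instance is the following. For $q>\tilde2$, the functions
\begin{equation}\label{v}
v_\eps(x):=(\eps^2+|x|^2)^{-m/2}\qquad\text{satisfy}\qquad-\Delta v_\eps=P\big(|x|v_\eps^{1/m}\big)\,v_\eps^q,\quad P(t):=m\big(n-(m+2)t^2\big).
\end{equation}
(They appear in \cite{LN}, and as supersolutions in \cite{DMS}.) Only the values of $P$ on $[0,1]$ are involved, and these are positive. Extend $P|_{[0,1]}$ to a smooth nonincreasing function $K$ with positive infimum, and take $f=K(|x|s^{1/m})s^q$ in a ball centered at the origin. A positive solution of \eqref{P} is radial by \cite{GNN}. By uniqueness for the Cauchy problem it is one of the $v_\eps$, which do not vanish on the boundary. So there is no positive solution. Most of our work goes into excluding sign-changing solutions, in arbitrary domains and down to the optimal exponent.

\subsection*{Non-existence above the Brezis-Turner exponent}

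\begin{theorem}\label{thm1}
Let $n\ge2$, let $\Omega\subset\R^n$ be a smooth bounded domain, and let $q\in(\qb,2^*-1)$. There exists $f\in C(\overline\Omega\times\R)$, odd and nondecreasing in $s$, satisfying $|f(x,s)|\le C|s|^q$ and \eqref{sup}, such that $u\equiv0$ is the only solution of \eqref{P}.
\end{theorem}

By \cite{BT}, no such $f$ exists for $q<\qb$. The theorem also shows that the exceptional set of parameters in \cite{SZ} can be nonempty. Moreover, without \eqref{AR}, oddness does not guarantee even one pair of nontrivial solutions.

\subsection*{Non-existence for Lane-Emden nonlinearities} In part of $\Omega\times\R$, the nonlinearity of Theorem \ref{thm1} is only slightly superlinear. Above $\tilde2$, even two-sided power bounds do not restore existence.

\begin{theorem}\label{thm2}
Let $n\ge3$, let $\Omega\subset\R^n$ be a smooth bounded domain, and let $q\in(\tilde2,2^*-1)$. There exists $a\in C^\infty(\R^n\times(0,\infty))$, with $0<\inf a\le\sup a<\infty$, such that $u\equiv0$ is the only solution of
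\begin{equation}\label{LE}
-\Delta u=a(x,|u|)\,|u|^{q-1}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega.
\end{equation}
\end{theorem}

In particular, the convergence of $f/s^q$ assumed in \cite{GS} cannot be replaced by bounds from above and below.

\subsection*{Existence under controlled dependence on $x$} Let $\lambda_1$ be the first Dirichlet eigenvalue of $\Omega$.

\begin{theorem}\label{thm3}
Let $n\ge2$ and let $\Omega\subset\R^n$ be a smooth bounded domain. Let $f$ be locally Lipschitz on $\overline\Omega\times[0,\infty)$, with $f(x,0)=0$. Assume that, uniformly in $x$,
\begin{equation}\label{h3}
\limsup_{s\to0^+}\frac{f(x,s)}s<\lambda_1<\liminf_{s\to+\infty}\frac{f(x,s)}s,\qquad\lim_{s\to+\infty}\frac{f(x,s)}{s^{p-1}}=0,
\end{equation}
where $p=2^*$ if $n\ge3$, and $p$ is any number in $(2,\infty)$ if $n=2$. Assume also that
\begin{equation}\label{grad}
|\nabla_xf|\le C(1+|f|)\qquad\text{a.e.\ in }\Omega\times(0,\infty).
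\end{equation}
Then \eqref{P} has a positive solution.
\end{theorem}

Condition \eqref{grad} is void when $f=f(s)$. In that case Theorem \ref{thm3} shows that the extra hypotheses on $\Omega$ or $f$ in \cite{dFLN,Li} are not needed for existence. The proof is independent of the previous ones. It adapts an estimate for stable solutions due to Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS}. Such estimates were combined with Morse index bounds and the Pohozaev identity by Figalli and Zhang \cite{FZ}, for supercritical problems.

\begin{remark}
We do not decide the endpoint $q=\qb$ in Theorem \ref{thm1}, nor whether Theorem \ref{thm2} extends to $\qb<q\le\tilde2$.
\end{remark}

The table records whether a nontrivial solution is guaranteed for every $f$ in a given class that satisfies \eqref{sub}, \eqref{sup} and $sf\ge0$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
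\hline
Range & $f$ continuous & $c|s|^q\le|f|\le C|s|^q$ & $f$ locally Lipschitz, with \eqref{grad}\\
\hline
$1<q<\qb$ & yes \cite{BT} & yes \cite{BT} & yes\\
$\qb<q\le\tilde2$ & no & unknown & yes\\
$\tilde2<q<2^*-1$ & no & no & yes\\
\hline
\end{tabular}
\end{center}

\subsection*{Structure of the paper} Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{s1}, \ref{s2} and \ref{s3}, respectively. The three sections can be read separately, and the notation introduced in each is local to it.

\section{Non-existence above the Brezis-Turner exponent}\label{s1}

We assume that $0\in\partial\Omega$ and set $\delta:=\operatorname{dist}(\cdot,\partial\Omega)$. The nonlinearity has two parts. The first is read off a family of profiles increasing to a function $U$ that is singular at $0$. It forces solutions with $|u|\le U$ to vanish, and solutions that are large around $0$ to be unbounded. The second part provides superlinearity. It grows so slowly that every remaining solution is close to a large multiple of an eigenfunction, and is therefore large around $0$.

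\subsection{The profiles}

Let $G$ be the Green function of $\Omega$, and let $\G[g](x):=\int_\Omega G(x,y)g(y)\,dy$. We use the classical estimates, valid for $n\ge2$ (see \cite{Zh,CZ}),
\begin{equation}\label{green}
\frac{c\,\delta(x)\delta(y)}{(|x-y|+\delta(x)+\delta(y))^n}\le G(x,y)\le C\min\left\{\frac{\delta(x)}{|x-y|^{n-1}},\frac{\delta(x)\delta(y)}{|x-y|^n}\right\}.
\end{equation}
For $\eps\ge0$ we define in $\Omega$
\[
w_\eps:=\frac{\delta}{(\eps+|x|)^{m+1}},\qquad g_\eps:=\big(w_\eps^q-\delta^{-1/2}\big)_+,\qquad\xi:=\G[\delta^{-1/2}],\qquad u_\eps:=\G[g_\eps]+2\xi,\qquad U:=u_0.
\]
On the inner normal near $0$ we have $w_0^q=\delta^{-m-2}$, so $g_0\not\equiv0$. On the other hand $g_\eps\equiv0$ for large $\eps$. Let $\eps_0>0$ be the least value for which this happens, so that $u_{\eps_0}=2\xi$.

\begin{lemma}\label{prof}
There are $c,C>0$ such that
\begin{equation}\label{comp}
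c\delta\le\xi\le C\delta\qquad\text{and}\qquad cw_\eps\le u_\eps\le Cw_\eps\qquad\forall\eps\in[0,\eps_0].
\end{equation}
The function $u_\eps(x)$ is continuous on $\Omega\times[0,\eps_0]$ and strictly decreasing in $\eps$. As $\eps'\to\eps$, the quotient $(u_{\eps'}-u_\eps)/\delta$ tends to zero uniformly in $\Omega$ if $\eps>0$, and uniformly in $\Omega\setminus B_r$ for each $r>0$ if $\eps=0$.
\end{lemma}

\begin{proof}
The bounds for $\xi$ follow from \eqref{green} and from $\int_{\Omega\cap B_r(x)}\delta^{-1/2}\le Cr^{n-1/2}$. Since
\[
\G[w_\eps^q]\le u_\eps\le\G[w_\eps^q]+2\xi\qquad\text{and}\qquad\delta\le Cw_\eps,
\]
it remains to compare $\G[w_\eps^q]$ with $w_\eps$.

Fix $x$, put $R:=\eps+|x|$, and note that $w_\eps^q(y)\le(\eps+|y|)^{-m-2}$. If $|x-y|<R/2$ then $\eps+|y|\ge R/2$, and otherwise $|x-y|\ge(R+|y|)/5$. Hence
\[
\frac{\G[w_\eps^q](x)}{\delta(x)}\le\frac C{R^{m+2}}\int_{B_{R/2}(x)}\frac{dy}{|x-y|^{n-1}}+C\int_{\R^n}\frac{dy}{|y|^{m+1}(R+|y|)^n}\le\frac C{R^{m+1}},
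\]
where we used $m+1<n$. Conversely, as $R$ is bounded, $\Omega\cap B_R$ contains a ball of radius $cR$ on which $\delta\ge cR$. For $y$ in this ball, $w_\eps^q(y)\ge cR^{-m-2}$ and $G(x,y)\ge c\delta(x)R^{1-n}$. This proves \eqref{comp}.

If $\eps<\eps'\le\eps_0$, then $g_\eps\ge g_{\eps'}$, strictly on the nonempty open set $\{g_\eps>0\}$. Thus $u_\eps>u_{\eps'}$. If $\eps'\to\eps>0$, then $g_{\eps'}\to g_\eps$ uniformly. If $\eps'\to0$, the convergence is uniform away from $0$ and holds in $L^1(\Omega,\delta\,dx)$. The remaining statements now follow from the upper bounds in \eqref{green}.
\end{proof}

We can therefore define a continuous function on $\Omega\times[0,\infty)$, nondecreasing in $s$, by
\[
f_0(x,s):=\begin{cases}0&\text{if }s\le2\xi(x),\\ g_\eps(x)&\text{if }s=u_\eps(x),\ \eps\in[0,\eps_0],\\ g_0(x)&\text{if }s\ge U(x).\end{cases}
\]
By \eqref{comp}, for some $c_0,C>0$,
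\begin{equation}\label{f0}
c_0\min\{s,U\}^q-\delta^{-1/2}\le f_0(x,s)\le\big(Cs^q-\delta^{-1/2}\big)_+.
\end{equation}
We also need the barrier $\psi:=\delta+4\delta^{3/2}$. Near $\partial\Omega$ we have $\Delta\psi=3\delta^{-1/2}+O(1)$, so we may fix $r_0>0$ and $M\ge1$ such that
\begin{equation}\label{psi}
\Delta\psi\ge2\delta^{-1/2}\quad\text{in }\Omega\cap B_{r_0},\qquad M\psi\ge2\xi\quad\text{in }\Omega.
\end{equation}

\subsection{The superlinear term}

The next lemma is a genericity statement in the spirit of \cite{Uh}.

\begin{lemma}\label{gen}
There exists $\rho\in C(\overline\Omega)$, with $0<\rho\le1$ in $\overline\Omega$, such that $\partial_\nu\varphi(0)\ne0$ whenever $\lambda\in\R$ and $\varphi\in H^1_0(\Omega)\setminus\{0\}$ solves $-\Delta\varphi=\lambda\rho\varphi$.
\end{lemma}

\begin{proof}
Let $X_0$ be the open set of positive functions in $C(\overline\Omega)$. Let $X_k$ consist of those $\rho\in X_0$ whose first $k$ eigenvalues are simple and have eigenfunctions with nonzero normal derivative at $0$. Each $X_k$ is open. By Baire's theorem and a final normalization, it suffices to show that $X_k$ is dense in $X_{k-1}$.

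Let $\rho\in X_{k-1}$, and consider the weights $\rho+tb$ with $b\in C(\overline\Omega)$. We apply analytic perturbation theory \cite{Ka} to the compact self-adjoint operators $\G[(\rho+tb)\,\cdot\,]$ on $H^1_0(\Omega)$. Suppose that the $k$-th eigenspace has an orthonormal basis $\varphi_1,\dots,\varphi_d$ with $d\ge2$. The eigenvalue splits unless the matrix $(\int b\varphi_i\varphi_j)$ is a multiple of the identity. This cannot be so for all $b$, as it would give $\varphi_1^2\equiv\varphi_2^2$ and $\varphi_1\varphi_2\equiv0$. After finitely many small perturbations, the $k$-th eigenvalue $\lambda$ is thus simple, with eigenfunction $\varphi$.

Suppose that $\partial_\nu\varphi(0)=0$, and fix $p>n$. If $\int b\varphi^2=0$, the $t$-derivative of the eigenvalue vanishes at $t=0$, and that of the eigenfunction solves
\[
(-\Delta-\lambda\rho)\dot\varphi=\lambda b\varphi.
\]
By unique continuation $\varphi\ne0$ a.e.\ (see \cite{dFG}), so these right-hand sides are dense in $\{g\in L^p(\Omega):\int g\varphi=0\}$. By the Fredholm alternative, the functions $\dot\varphi$ are dense in $W^{2,p}(\Omega)\cap H^1_0(\Omega)$ modulo $\R\varphi$. One of them therefore has $\partial_\nu\dot\varphi(0)\neq0$, and then $\rho+tb\in X_k$ for small $t\ne0$.
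\end{proof}

Fix such a $\rho$. Given a continuous nondecreasing function $\mu:[0,\infty)\to[0,\infty)$, we consider $z\in C^1(\overline\Omega)$, vanishing on $\partial\Omega$, such that for some measurable $\tau$
\begin{equation}\label{z}
-\Delta z=\rho\,\mu(|\tau|)\,\tau,\qquad|\tau|\le|z|,\qquad|\tau-z|\le2U\qquad\text{in }\Omega.
\end{equation}
We say that $z$ is \emph{large around the origin} if, for some $r\in(0,r_0]$,
\begin{equation}\label{large}
z\ge0\quad\text{in }\Omega\cap B_r,\qquad z\ge2U+M\psi\quad\text{on }\Omega\cap\partial B_r.
\end{equation}

\begin{lemma}\label{mu}
There is an unbounded $\mu$ as above, with $\mu(s)\le s^{q-1}$ and $\mu=0$ on $[0,2\sup\xi]$, such that for every $z\not\equiv0$ satisfying \eqref{z} either $z$ or $-z$ is large around the origin.
\end{lemma}

\begin{proof}
We first claim that for each integer $k\ge1$ there is $A_k\ge1$ with the following property. For any $\mu$, if $z$ satisfies \eqref{z} and $A:=\|z\|_\infty$ satisfies
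\begin{equation}\label{Ak}
A\ge A_k,\qquad\mu(A)\le k,\qquad\mu(A)-\mu(\sqrt A)\le1/A_k,
\end{equation}
then $z$ or $-z$ is large around the origin.

Otherwise there are counterexamples $(\mu_j,z_j,\tau_j)$ with $\alpha_j:=\|z_j\|_\infty\to\infty$, along which $\mu_j(\alpha_j)$ and $\mu_j(\sqrt{\alpha_j})$ tend to the same $\lambda\in[0,k]$. As $|\Delta z_j|\le k\alpha_j$, a subsequence of $z_j/\alpha_j$ converges in $C^1(\overline\Omega)$ to some $\varphi\not\equiv0$. By \eqref{z}, $\tau_j/\alpha_j\to\varphi$ pointwise in $\Omega$. At points where $\varphi\ne0$ we eventually have $\sqrt{\alpha_j}\le|\tau_j|\le\alpha_j$, so $\mu_j(|\tau_j|)\to\lambda$ there. Dominated convergence gives $-\Delta\varphi=\lambda\rho\varphi$. By Lemma \ref{gen}, up to a change of sign, there are $c>0$ and $r\in(0,r_0]$ such that $z_j\ge c\alpha_j\delta$ in $\Omega\cap\overline B_r$ for large $j$. On $\Omega\cap\partial B_r$ we have $2U+M\psi\le C_r\delta$ by \eqref{comp}. Hence \eqref{large} holds for large $j$, a contradiction.

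We may take $A_k$ increasing. Choose $T_0\ge A_1$ and set $T_k:=T_{k-1}+A_{k+1}$. Let $\beta$ vanish on $(-\infty,T_0]$ and increase affinely from $k-1$ to $k$ on $[T_{k-1},T_k]$. Define $\mu(s):=\beta(\log_2\log_2s)$ for $s>1$, and $\mu:=0$ on $[0,1]$. If $T_0$ is large, then $\mu(s)\le s^{q-1}$ and $\mu=0$ on $[0,2\sup\xi]$.

Let $z\not\equiv0$ satisfy \eqref{z}, and let $A=\|z\|_\infty$. Then $\mu(A)>0$, for otherwise $z$ would be harmonic. Thus $t:=\log_2\log_2A$ lies in some $(T_{k-1},T_k]$. We have $A\ge T_{k-1}\ge A_k$, $\mu(A)\le k$, and $\mu(A)-\mu(\sqrt A)=\beta(t)-\beta(t-1)\le1/A_k$. This is \eqref{Ak}.
\end{proof}

With this $\mu$, we set $h(s):=s\mu(s)$ and, for $x\in\Omega$ and $s\ge0$,
\begin{equation}\label{f}
f(x,s):=f_0(x,s)+\rho(x)\,h(\sigma(x,s)),\qquad\sigma(x,s):=\max\big\{\min\{s,\delta^{-1/(2q)}\},\ s-U\big\}.
\end{equation}
We extend $f$ as an odd function of $s$. It is nondecreasing in $s$, and $|f|\le C|s|^q$ because $0\le\sigma\le s$. By \eqref{f0}, when $s\ge0$ ranges in a bounded set and $\delta(x)$ is small, $f(x,s)=\rho(x)h(s)$. Hence $f$ extends continuously to $\overline\Omega\times\R$.

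To check superlinearity at infinity, fix $\theta\in(0,1/2)$ with $2\theta^q\le c_02^{-q}$. If $\sigma\ge\theta s$, then $f\ge(\min\rho)\,\theta s\,\mu(\theta s)$. If $\sigma<\theta s$, then $\delta^{-1/2}<\theta^qs^q$ and $U>s/2$, so $f\ge\theta^qs^q$ by \eqref{f0}. Thus \eqref{sup} holds.

Finally, $h(\sigma)\le\delta^{-1/2}$ when $0\le s\le U$, and therefore
\begin{equation}\label{leaf}
g_\eps\le f(x,u_\eps)\le g_\eps+\delta^{-1/2}\quad\forall\eps\in[0,\eps_0],\qquad\quad f(x,s)\le0\quad\forall s\le2\xi(x).
\end{equation}

\subsection{Sliding along the profiles}

In the next two lemmas, which are instances of the classical sweeping principle, $u$ is a solution of \eqref{P} with $f$ given by \eqref{f}.

\begin{lemma}\label{down}
Let $D\subset\Omega$ be open. If $u\le U$ in $D$ and $u\le0$ on $\partial D$, then $u\le0$ in $D$.
\end{lemma}

\begin{proof}
Let $\eps$ be the largest number in $[0,\eps_0]$ such that $u\le u_\eps$ in $D$. By \eqref{leaf} and the monotonicity of $f$,
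\[
-\Delta u\le g_\eps+\delta^{-1/2}=-\Delta(u_\eps-\xi)\qquad\text{in }D.
\]
As $u_\eps-\xi\ge0$, the maximum principle gives $u\le u_\eps-\xi\le u_\eps-c\delta$ in $D$.

If $0<\eps<\eps_0$, Lemma \ref{prof} allows us to increase $\eps$, a contradiction. Suppose that $\eps=0$. Since $|u|\le C\delta$, by \eqref{comp} there is $r>0$ such that $u\le u_{\eps'}$ in $D\cap B_r$ for all small $\eps'$. In $D\setminus B_r$ the same inequality holds for small $\eps'$ by Lemma \ref{prof}, again a contradiction. Thus $\eps=\eps_0$, that is, $u\le2\xi$. By \eqref{leaf}, $u$ is then subharmonic in $D$, and the conclusion follows.
\end{proof}

\begin{lemma}\label{up}
There is no $r\in(0,r_0]$ such that $u\ge0$ in $\Omega\cap B_r$ and $u\ge U+M\psi$ on $\Omega\cap\partial B_r$.
\end{lemma}

\begin{proof}
Suppose that there is one, and let $D:=\Omega\cap B_r$. The function $u-M\psi$ is superharmonic in $D$ and nonnegative on $\partial D$. By \eqref{psi}, $u\ge2\xi=u_{\eps_0}$ in $D$.

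Let $\eps$ be the least number in $[0,\eps_0]$ such that $u\ge u_\eps$ in $D$, and assume that $\eps>0$. By \eqref{leaf} and \eqref{psi},
\[
-\Delta(u-u_\eps-\psi)\ge g_\eps-\big(g_\eps+2\delta^{-1/2}\big)+\Delta\psi\ge0\qquad\text{in }D.
\]
The function $u-u_\eps-\psi$ vanishes on $\partial\Omega$ and is nonnegative on $\Omega\cap\partial B_r$. Hence $u\ge u_\eps+\delta$ in $D$, and Lemma \ref{prof} allows us to decrease $\eps$. It follows that $\eps=0$, so $u\ge U$ in $D$. This is impossible, because $u$ is bounded and $U\ge c|x|^{-m}$ on the inner normal near $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $u$ solve \eqref{P} with $f$ given by \eqref{f}, and set
\[
\tau:=\operatorname{sign}(u)\,(|u|-U)_+,\qquad z:=\G\big[\rho\,\mu(|\tau|)\,\tau\big]\in C^1(\overline\Omega).
\]
Since $0\le h(\sigma(x,s))-h((s-U)_+)\le\delta^{-1/2}$, we have
\[
\big|f(x,u)-\rho\,\mu(|\tau|)\,\tau\big|\le g_0+\delta^{-1/2},
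\]
whence $|u-z|\le U$. It follows that $|\tau|\le|z|$ and $|\tau-z|\le2U$, so \eqref{z} holds.

Suppose that $z\not\equiv0$. As $f$ is odd, by Lemma \ref{mu} we may assume \eqref{large}. Then $-u\le U$ in $D:=\Omega\cap B_r$, and $u\ge U+M\psi$ on $\Omega\cap\partial B_r$. Lemma \ref{down}, applied to $-u$, gives $u\ge0$ in $D$. This contradicts Lemma \ref{up}.

Hence $z\equiv0$ and $|u|\le U$. Lemma \ref{down}, applied to $u$ and $-u$ with $D=\Omega$, gives $u\equiv0$.
\end{proof}

\section{Non-existence for Lane-Emden nonlinearities}\label{s2}

Now $(n-2)/2<m<n-2$. With a power lower bound on $f$, large solutions need not resemble eigenfunctions, and the argument of Section \ref{s1} does not apply. We place copies of the family \eqref{v} at the points of a lattice that becomes finer as $|u|$ grows.

\subsection{The coefficient}

Let $L\ge10$ be a large parameter and let $\eta:=L^{-m-2}$. We have $P(1)=m(n-2-m)>0$, and the derivative of $t^2P(t)$ at $t=1$ is $2m(n-2m-4)<0$. Fix $\gamma\in(0,1)$ such that $P\ge P(1)/2$ and $t^2P(t)\le P(1)$ on $[1,1+\gamma]$. Fix also a smooth nonincreasing $\zeta$, equal to $1$ on $[0,1]$ and to $0$ on $[1+\gamma,\infty)$. For large $L$, the function $K:=\eta+(P-\eta)\zeta$ is nonincreasing, and
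\begin{equation}\label{K}
K=P\ \text{ on }[0,1],\qquad K=\eta\ \text{ on }[2,\infty),\qquad t^2K(t)\le P(1)\ \text{ for }1\le t\le\sqrt{P(1)/\eta}.
\end{equation}

For $k\in\Z$ let $\Lambda_k:=2^kL\Z^n$ and $d_k:=\operatorname{dist}(\cdot,\Lambda_k)$. Choose a nonnegative $\chi\in C_c^\infty((1/2,2))$ with $\sum_k\chi(2^{-k}\ell)=1$ for all $\ell>0$, and define
\[
a(x,s):=\sum_{k\in\Z}\chi(2^{-k}\ell)\,K\big(d_k(x)/\ell\big),\qquad\ell:=s^{-1/m}.
\]
Only the indices with $2^{k-1}<\ell<2^{k+1}$ contribute, and we call them \emph{active}. Clearly $\eta\le a\le mn$. The function $a$ is smooth, since $K$ is a polynomial in $t^2$ near $0$ and, for active $k$, $K(d_k/\ell)=\eta$ unless $d_k<2^{k+2}<2^kL/2$. The equation in \eqref{LE} is invariant under $u\mapsto2^{jm}u(2^j\,\cdot)$ for $j\in\Z$.

\begin{lemma}\label{down2}
Let $B$ be a ball centered at $0$, let $\eps_1>0$, and let $1\le T\le\sqrt{P(1)/\eta}$. Let $w\ge0$ be Lipschitz on $\overline B$, with
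\[
-\Delta w\le K\big(|x|w^{1/m}\big)w^q\quad\text{and}\quad w\le T^m|x|^{-m}\quad\text{in }B,\qquad w<v_{\eps_1}\quad\text{on }\partial B.
\]
Then $w<v_{\eps_1}$ in $B$. In particular, $w\equiv0$ if $w=0$ on $\partial B$.
\end{lemma}

\begin{proof}
By \eqref{v} and \eqref{K}, the functions $t^mv_0$ with $1\le t\le T$ are supersolutions of $-\Delta v=K(|x|v^{1/m})v^q$ in $B\setminus\{0\}$, and the $v_\eps$ are solutions. Let $t$ decrease from $T$ to $1$, and then let $\eps$ increase from $0$ to $\eps_1$. This gives a continuous family of functions $\overline B\to(0,+\infty]$. All of them exceed $w$ on $\partial B$, and the first is at least $w$ in $B$. If one of them is at least $w$, then it is strictly larger on $\overline B$ by the strong maximum principle, since the nonlinearity is locally Lipschitz. By compactness the strict inequality persists for nearby parameters. It therefore holds along the whole family. For the last statement, let $\eps_1\to\infty$.
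\end{proof}

\begin{lemma}\label{up2}
Let $J\in\Z$, $y\in\Lambda_J$ and $R:=2^{J-1}$. No $u\in C^1(\overline B_R(y))$ solving the equation in \eqref{LE} satisfies $u>R^{-m}$ on $\overline B_R(y)$.
\end{lemma}

\begin{proof}
Let $0<\eps\le R$, $x\in B_R(y)$ and $s=v_\eps(x-y)$. Then $|x-y|\le\ell\le2^J$. Every active $k$ thus satisfies $k\le J$ and $|x-y|<2^{k+1}$, so $d_k(x)=|x-y|$. By \eqref{v}, $v_\eps(\cdot-y)$ solves the equation in $B_R(y)$.

If $u>R^{-m}$, then $u>v_R(\cdot-y)$ in the ball, and $u>v_\eps(\cdot-y)$ on its boundary for every $\eps$. By the strong maximum principle no contact occurs as $\eps$ decreases to $0$. Hence $u(y)>\eps^{-m}$ for all small $\eps$, which is absurd.
\end{proof}

\subsection{Induction on scales}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix constants depending only on $n$ and $q$:
\[
C_1:=\max\big\{2^{m+2}mn,\ n^{(m+2)/2}\big\},\qquad C_2:=C_1/P(1),\qquad N:=\max\big\{4,(2C_2)^{1/m}\big\},
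\]
and assume $L\ge4N$. We extend solutions by zero outside their domain, and consider the property
\begin{equation}\tag{$H_j$}
|u|\le\max\big\{2^{-jm},\ N^md_j^{-m}\big\}\qquad\text{in }\R^n.
\end{equation}
We will show that, for large $L$, $(H_j)$ implies $(H_{j+1})$. By scaling it is enough to take $j=0$, provided we allow $u$ to solve \eqref{LE} in an arbitrary dilate $\Omega'$ of $\Omega$. In the three claims below, $u$ is such a solution and satisfies $(H_0)$, and $\ell=|u|^{-1/m}$.

\medskip\noindent\textbf{Claim 1:} \emph{Where $u\ne0$ we have $d_k\ge d_0$ for all active $k$, and}
\begin{equation}\label{c1}
a(x,|u|)\,|u|^q\le K\big(d_0|u|^{1/m}\big)|u|^q\le C_1d_0^{-m-2}.
\end{equation}

For $k\ge0$ we have $\Lambda_k\subset\Lambda_0$. If $k<0$ is active, then $\ell<1$, so $(H_0)$ gives $d_0\le N\ell<2^kL/2$, and hence $d_k=d_0$. The first inequality in \eqref{c1} follows because $K$ is nonincreasing. If $d_0<2\ell$, the second follows from $|u|^q=\ell^{-m-2}$. Otherwise $K(d_0/\ell)=L^{-m-2}$, and it follows from $(H_0)$, $d_0\le\sqrt nL$ and $N\le L$.

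By Kato's inequality, each of the functions $w=|u|$ and $w=u_-$ then satisfies
\begin{equation}\label{kato}
-\Delta w\le K\big(d_0w^{1/m}\big)w^q\le C_1d_0^{-m-2}\qquad\text{in }\R^n.
\end{equation}

\medskip\noindent\textbf{Claim 2:} \emph{Let $\kappa>0$. If $L$ is large, depending only on $n,q,\Omega,\kappa$, then $|u|\le\kappa$ on $\{d_0\ge L/4\}$.}

\smallskip
Otherwise there are $L_i\to\infty$, solutions $u_i$ in dilates $\Omega_i$, and points $x_i$ with $d_0(x_i)\ge L_i/4$ and, say, $u_i(x_i)>\kappa$. Set $\tilde u_i(x):=u_i(x_i+L_ix)$. Let $\tilde\Omega_i$ be the rescaled domain, and let $\tilde d_i$ be the distance from the rescaled lattice $\Lambda_0$. Along a subsequence these lattices converge to a translate $Z$ of $\Z^n$, with $\operatorname{dist}(0,Z)\ge1/4$. We have
\[
|\tilde u_i|\le1+N^mL_i^{-m}\tilde d_i^{-m},\qquad|\Delta\tilde u_i|\le e_i\ \text{ in }\tilde\Omega_i,\qquad-\Delta|\tilde u_i|\le e_i\ \text{ in }\R^n,
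\]
where $e_i:=C_1L_i^{-m}\tilde d_i^{-m-2}$. Since $m+2<n$, $e_i\to0$ in $L^1_{\rm loc}(\R^n)$, and also locally uniformly off $Z$.

Suppose first that $\operatorname{dist}(0,\partial\tilde\Omega_i)$ is bounded along a subsequence. The nonnegative measures $\Delta|\tilde u_i|+e_i$ have locally bounded mass. So a subsequence of $|\tilde u_i|$ converges in $L^1_{\rm loc}$ to a subharmonic function $w$, with $0\le w\le1$. There is $\theta>0$ such that $|B_r(x)\setminus\Omega|\ge\theta|B_r|$ for all $x\in\partial\Omega$ and $r>0$, and the same holds for each $\tilde\Omega_i$. Hence the mean of $w$ over $B_r$ is at most $(1-\theta/2)\sup w$ for large $r$. But the means of a bounded subharmonic function over $B_r$ tend to its supremum as $r\to\infty$. Thus $w\equiv0$. The mean value inequality in $B_{1/8}$ then gives $\tilde u_i(0)\to0$, a contradiction.

Therefore $\operatorname{dist}(0,\partial\tilde\Omega_i)\to\infty$. A subsequence of $\tilde u_i$ converges, in $L^1_{\rm loc}$ and locally uniformly off $Z$, to a bounded harmonic function on $\R^n$. This is a constant, not smaller than $\kappa$. Fix $J\ge0$ with $2^{-(J-1)m}<\kappa/2$, and let $y_i$ be a point of $\Lambda_J$ nearest to $x_i$. For large $i$, the ball $B:=B_{L_i/4}(y_i)$ lies in $\Omega_i$ and $u_i\ge\kappa/2$ on $\partial B$. In $B$ we have $d_0=|x-y_i|$. Since $-\Delta|x|^{-m}=P(1)|x|^{-m-2}$, the maximum principle and \eqref{kato} give $(u_i)_-\le C_2|x-y_i|^{-m}$ in $B$. By Lemma \ref{down2} with $T=N$, $(u_i)_-$ vanishes in $B$. So $u_i$ is superharmonic there, and $u_i\ge\kappa/2$ in $B$. This contradicts Lemma \ref{up2}.

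\medskip\noindent\textbf{Claim 3:} \emph{If $L$ is large, depending only on $n,q,\Omega$, then $u$ satisfies $(H_1)$.}

\smallskip
We apply Claim 2 with some $\kappa\le2^{-m-1}$, to be fixed below in terms of $n$ and $q$. It remains to estimate $u$ in the balls $B:=B_{L/4}(y)$ with $y\in\Lambda_0$, and we know that $|u|\le\kappa$ on $\partial B$. If $y\in\Lambda_1$, then \eqref{kato} and the maximum principle give
\[
|u|\le\kappa+C_2|x-y|^{-m}\le\max\big\{2^{-m},N^md_1^{-m}\big\}\qquad\text{in }B.
\]

Let now $y\notin\Lambda_1$, and let $x\in B\setminus B_N(y)$ with $u(x)\neq0$. Then $|u(x)|\le1$. If $a(x,|u(x)|)\ne\eta$, then $d_k<2\ell$ for some active $k$. We cannot have $k\le0$, since this would give $4\le d_0\le d_k<2\ell<4$. So $k\ge1$, and $\ell>d_1/2\ge3L/8$. In both cases $a|u|^q\le CL^{-m-2}$ at $x$. Hence
\[
-\Delta|u|\le C_1|x-y|^{-m-2}\mathbf 1_{B_N(y)}+CL^{-m-2}\qquad\text{in }B.
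\]
Comparison with the Newtonian potential of this radial source yields
\begin{equation}\label{newton}
|u|\le\kappa+C_3L^{-m}+C_3|x-y|^{2-n}\qquad\text{in }B,
\end{equation}
with $C_3=C_3(n,q)$. Since $m<n-2$, we can fix $R_1\ge N$ with $2C_3R_1^{2-n}<(4+R_1^2)^{-m/2}$. We choose $\kappa:=\frac14(4+R_1^2)^{-m/2}$, and we require $C_3L^{-m}\le\kappa$, $L>4R_1$ and $\eta R_1^2\le P(1)$. Then \eqref{newton} gives
\[
|u|<(4+R_1^2)^{-m/2}<2^{-m}\qquad\text{in }B\setminus B_{R_1}(y).
\]
In particular $|u|<v_2(\cdot-y)$ on $\partial B_{R_1}(y)$. In $B_{R_1}(y)$, $(H_0)$ gives $|u|\le R_1^m|x-y|^{-m}$. Lemma \ref{down2}, with $T=R_1$ and $\eps_1=2$, shows that $|u|<v_2(\cdot-y)\le2^{-m}$ there too. The claim is proved.

\medskip\noindent\textbf{Conclusion.} Fix $L$ as in Claim 3, and let $u$ solve \eqref{LE}. Being bounded, $u$ satisfies $(H_j)$ for all sufficiently negative $j$, and hence for all $j$. For large $j$ we have $d_j=|x|$ in $\Omega$. Letting $j\to\infty$ gives $|u|\le N^m|x|^{-m}$, and the rescaled form of \eqref{kato} gives $-\Delta|u|\le K(|x||u|^{1/m})|u|^q$ in $\R^n$. Lemma \ref{down2}, in a ball containing $\overline\Omega$, shows that $u\equiv0$.
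\end{proof}

\section{Existence under controlled dependence on $x$}\label{s3}

In the counterexamples, compactness is lost through concentration at a point. We show that under \eqref{grad} approximate mountain pass solutions can concentrate at one point at most, and that this is incompatible with the Pohozaev identity. Throughout the section, $f$ is as in Theorem \ref{thm3} and constants do not depend on $k$.

\subsection{Approximate solutions}

Choose $0<\mu_0<\lambda_1<\mu$ such that the first two inequalities in \eqref{h3} still hold with $\lambda_1$ replaced by $\mu_0$ or by $\mu$. Extend $f$ to a neighborhood of $\overline\Omega$ by composing with the nearest point projection. Let $\tilde f_k$ be a mollification so fine that $|\tilde f_k-f|\le k^{-2}$ and $|\nabla_x\tilde f_k|\le C(1+|\tilde f_k|)$ on $\overline\Omega\times[1/k,2k]$. Take a smooth nondecreasing $\vartheta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set
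\[
f_k(x,s):=\vartheta(ks)\big(1-\vartheta(s/k)\big)\tilde f_k(x,s)+\vartheta(s/k)\,\mu s.
\]
Then $f_k$ is smooth, vanishes for $s\le0$, and converges to $f$ locally uniformly for $s\ge0$. Let $F_k$ be its primitive. For large $k$ and $s\ge0$,
\begin{equation}\label{fk}
\begin{gathered}
\mu s-C\le f_k\le\mu_0s+Cs^{p-1},\qquad|f_k|\le C(1+|f|),\\
|\nabla_xf_k|\le C(1+|f_k|),\qquad|\nabla_xF_k|\le C(1+|F_k|).
\end{gathered}
\end{equation}
The last bound follows by integration, using $|f_k|\le f_k+C$ and $F_k\ge\mu s^2/2-Cs$.

The functional $J_k(u):=\int_\Omega\big(\frac12|\nabla u|^2-F_k(x,u)\big)$ is $C^2$ on $H^1_0(\Omega)$. It satisfies the Palais-Smale condition, because $f_k-\mu s_+$ is bounded and $-\Delta v=\mu v_+$ has no nontrivial solution in $H^1_0(\Omega)$. By \eqref{fk}, $J_k\ge c>0$ on a fixed small sphere. Also, $J_k(t\varphi_1)\le-ct^2+Ct$ for $t\ge0$, where $\varphi_1>0$ is the first eigenfunction.

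We use the following result of Lazer and Solimini \cite{LS}. Let a $C^2$ functional on a Hilbert space have the mountain pass geometry and satisfy the Palais-Smale condition, and let its Hessians be compact perturbations of the identity. Then it has a critical point of Morse index at most one at the mountain pass level. We thus obtain positive solutions $u_k\in C^\infty(\overline\Omega)$ of \eqref{P} with nonlinearity $f_k$, of Morse index at most one, with
\begin{equation}\label{level}
0<c\le J_k(u_k)\le C.
\end{equation}
Testing with $\varphi_1$ and using $f_k\ge\mu s-C$, we find $\int_\Omega(u_k+|f_k(x,u_k)|)\varphi_1\le C$. Hence
\begin{equation}\label{L1}
\{u_k\}\text{ is bounded in }W^{1,1}_{\rm loc}(\Omega).
\end{equation}
Moreover, for each smooth vector field $X$, the function $u=u_k$ satisfies the Pohozaev identity
\begin{equation}\label{poho}
\int_\Omega\Big[DX\,\nabla u\cdot\nabla u-\big(\tfrac12|\nabla u|^2-F_k\big)\operatorname{div}X+X\cdot\nabla_xF_k\Big]=\frac12\int_{\partial\Omega}|\nabla u|^2\,X\cdot\nu.
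\end{equation}

\subsection{An estimate in the region of stability}

For $v,w\in H^1(\Omega)$, let
\[
Q(v,w):=\int_\Omega\big(\nabla v\cdot\nabla w-\partial_sf_k(x,u_k)\,vw\big),\qquad Q(v):=Q(v,v).
\]
We say that $u_k$ is stable in a ball $B$ if $Q\ge0$ on $H^1_0(\Omega\cap B)$. The following argument is taken from \cite{CFRS}, and builds on \cite{SZu}. We give it in full because $f_k$ depends on $x$ and is not monotone.

\begin{lemma}\label{stab}
Let $u=u_k$ be stable in $B$, and let $\zeta\in C_c^\infty(B)$ be nonnegative. Then
\[
I:=\int_\Omega\zeta\,|\nabla u|\,|D^2u|\le C_\zeta\,E,\qquad\text{where}\quad E:=\int_\Omega\big(1+|\nabla u|^2+|F_k(x,u)|\big).
\]
\end{lemma}

\begin{proof}
Where $\nabla u\ne0$, put $e:=\nabla u/|\nabla u|$ and $\mathcal A^2:=|D^2u|^2-|D^2u\,e|^2$; elsewhere put $\mathcal A:=0$. In an orthonormal frame containing $e$, the quantity $\mathcal A$ bounds all entries of $D^2u$ except $u_{ee}$. Hence
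\begin{equation}\label{A}
|D^2u-\Delta u\ e\otimes e|\le C\mathcal A\qquad\text{where }\nabla u\ne0.
\end{equation}

Let $Y$ be a smooth extension of the inner unit normal, with $|Y|=1$ near $\partial\Omega$. Set $Z:=\zeta\nabla u$ and $w:=Y\cdot Z$. On $\partial\Omega$ we have $Z=|Z|Y$, so $|Z|-w\in H^1_0(\Omega\cap B)$. Stability gives
\[
0\le Q(|Z|-w)=Q(|Z|)-Q(w)-2Q(w,|Z|-w).
\]
Since $|DZ|^2-|\nabla|Z||^2=\zeta^2\mathcal A^2$ a.e., this means that
\[
\int_\Omega\zeta^2\mathcal A^2\le\sum_iQ(Z_i)-Q(w)-2Q(w,|Z|-w).
\]
We integrate by parts on the right. The only boundary term is $\frac12\int_{\partial\Omega}\partial_\nu(|Z|^2-w^2)$. It vanishes, because $|Z|^2-w^2=|Z-wY|^2$ near $\partial\Omega$ and $Z=wY$ on $\partial\Omega$.

Let $\mathcal L:=\Delta+\partial_sf_k(x,u)$. Differentiating the equation gives $\mathcal L\nabla u=-\nabla_xf_k$, which is $O(1+|\Delta u|)$ by \eqref{fk}. Thus $|\mathcal LZ|+|\mathcal Lw|\le C(1+|\nabla u|+|D^2u|)$. As $|Z|+|w|\le C\zeta|\nabla u|$, we obtain
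\begin{equation}\label{A2}
\int_\Omega\zeta^2\mathcal A^2\le C(E+I).
\end{equation}

Next, $\operatorname{div}(|\nabla u|\nabla u)=|\nabla u|(\Delta u+u_{ee})$, and $|\Delta u|\le-\Delta u+C$. By \eqref{A},
\[
2|\nabla u|\,|D^2u|\le-\operatorname{div}(|\nabla u|\nabla u)+C(1+\mathcal A)|\nabla u|.
\]
We multiply by $\zeta$ and integrate. The boundary term is controlled by $\int_{\partial\Omega}|\nabla u|^2$, which is at most $CE$ by \eqref{poho} with $X=-Y$. By the Cauchy-Schwarz inequality and \eqref{A2},
\[
I\le CE+C\int_\Omega\zeta\mathcal A|\nabla u|\le CE+C\sqrt{E(E+I)},
\]
and the lemma follows.
\end{proof}

\subsection{The energy bound}

\begin{proof}[Proof of Theorem \ref{thm3}]
We show that $\{u_k\}$ is bounded in $H^1_0(\Omega)$. Suppose that $E_k:=\int_\Omega|\nabla u_k|^2\to\infty$ along a subsequence, and set
\[
\alpha_k:=|\nabla u_k|^2/E_k,\qquad\beta_k:=F_k(x,u_k)/E_k.
\]
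We have $\int_\Omega\alpha_k=1$. By \eqref{level} and $F_k\ge-C$, both $\int_\Omega\beta_k$ and $\int_\Omega|\beta_k|$ tend to $1/2$. By \eqref{L1} and \eqref{fk}, $\alpha_k$ and $\beta_k$ tend to zero in measure.

Along a further subsequence, there is $x_0\in\overline\Omega$ such that each $y\in\overline\Omega\setminus\{x_0\}$ is the center of a ball in which $u_k$ is stable for large $k$. Indeed, either a subsequence is stable in all balls of a fixed radius, or there are balls $B^k$, shrinking to a point $x_0$, in which $u_k$ is unstable. In the second case $u_k$ is stable in every ball disjoint from $B^k$, since its Morse index is at most one.

By \eqref{fk},
\[
\big|\nabla|\nabla u_k|^2\big|+\big|\nabla[F_k(x,u_k)]\big|\le C|\nabla u_k|\,|D^2u_k|+C\big(1+|F_k(x,u_k)|\big).
\]
Lemma \ref{stab} thus shows that $\alpha_k$ and $\beta_k$ are bounded in $W^{1,1}$ near each $y\ne x_0$, up to the boundary. By compactness in $L^1$ and convergence in measure, they tend to zero in $L^1(\Omega\setminus B_r(x_0))$ for each $r>0$. Hence, as measures on $\overline\Omega$,
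\[
\alpha_k\rightharpoonup\delta_{x_0},\qquad\beta_k\rightharpoonup\tfrac12\delta_{x_0},\qquad|\beta_k|\rightharpoonup\tfrac12\delta_{x_0}.
\]

Choose $X$ tangent to $\partial\Omega$, with $X(x_0)=0$ and $DX(x_0)$ the identity. If $x_0\in\Omega$, it suffices to cut off $x-x_0$. If $x_0\in\partial\Omega$, we cut off the dilation field of a chart that flattens the boundary. Now divide \eqref{poho} by $E_k$ and let $k\to\infty$. The term $X\cdot\nabla_xF_k$ disappears, by \eqref{fk} and $X(x_0)=0$, and we are left with
\[
1-n\Big(\frac12-\frac12\Big)=0,
\]
a contradiction.

So a subsequence of $u_k$ converges weakly in $H^1_0(\Omega)$, and a.e., to some $u\ge0$. By \eqref{h3}, \eqref{fk} and Vitali's theorem, $f_k(x,u_k)\to f(x,u)$ in $L^{p/(p-1)}(\Omega)$ and $F_k(x,u_k)\to F(x,u)$ in $L^1(\Omega)$. Hence $u_k\to u$ strongly in $H^1_0(\Omega)$, the limit solves \eqref{P}, and $u\not\equiv0$ by \eqref{level}. Finally, $u$ is bounded by the Brezis-Kato theorem \cite{BK} and elliptic regularity, and it is positive by the strong maximum principle.
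\end{proof}

\end{document}
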